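\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\jj}{\mathbf{j}}

\begin{document}

\title{Anomalous diffusion forces the heat kernel to oscillate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\p(t,x,y)$ be a symmetric heat kernel on a doubling metric measure space
which satisfies the usual upper and near-diagonal lower bounds with time scale
$r^w$. We consider the anomalous case, which for a geodesic metric means $w>2$.
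Without assuming any self-similarity or symmetry, we show that
$t\mapsto\p(t,x,x)$ oscillates at almost every point as $t\to0$, and that the
oscillation has positive entropy. Thus the diagonal does not vary regularly, not
even up to a periodic or almost periodic function of $\log t$. On Ahlfors regular
spaces the exceptional set has positive codimension. On those which are geodesic,
the amplitude is bounded below explicitly in terms of the spectral and walk
dimensions alone. The results apply to diffusions and to jump processes, to all
generalised Sierpi\'nski carpets, and to all post-critically finite self-similar
sets with a regular harmonic structure of spectral dimension greater than one.
For $t\to\infty$, they hold for the return probabilities of random walks on
unimodular random graphs which satisfy the same bounds.
\end{abstract}

\section{Introduction}\label{sec:intro}

The subject of this paper is the reason why on-diagonal heat kernels oscillate.
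We show that a space-time scaling slower than the classical one is by itself
sufficient, and that the oscillation it produces is almost nowhere periodic.

Oscillations have been found in a number of models with an explicit structure.
Cartwright \cite{Car} met them in the return probabilities of random walks on
direct sums of groups. Grabner and Woess \cite{GW} obtained a periodic function
of $\log n$ for the Sierpi\'nski graph, and Kr\"on and Teufl \cite{KT} treated
further self-similar graphs. Bendikov, Cygan and Woess \cite{BCW}, whose paper is
our starting point, proved that the on-diagonal heat kernel of a homogeneous
hierarchical Laplacian never varies regularly. For the fractional derivative on
$\mathbb{Q}_p$ they showed that it is a power of $t$ times a non-constant periodic
function of $\log t$.

For diffusions on fractals, the question whether $t^{d_s/2}\p(t,x,x)$ converges
as $t\to0$ goes back to Barlow and Perkins \cite{BP}. Here $d_s$ is the spectral
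dimension. The strongest results known to us are those of Kajino. In \cite{Ka1}
he proved that the limit fails to exist almost everywhere on a class of
post-critically finite (p.c.f.) self-similar sets, and everywhere on certain
gaskets. In \cite{Ka2} he excluded both regular variation and periodicity at
almost every point of generalised Sierpi\'nski carpets and of most nested
fractals, though not of the standard gaskets. He also excluded regular variation
on p.c.f.\ sets with a certain topological property. These results rest on
self-similarity, together with symmetry or topological assumptions. They support
the general belief, recalled at the beginning of \cite{Ka1}, that heat kernels on
fractals are highly oscillatory.

We prove this from the heat kernel bounds alone. A model for such a statement is
the theorem of Kajino and Murugan \cite{KM} that sub-Gaussian bounds force the
energy measures to be singular. Our tool is the map $x\mapsto\p(t,x,\cdot)$ into
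$\mathcal{L}^2$, used by B\'erard, Besson and Gallot \cite{BBG} on manifolds. On
groups, maps of this kind give gradient bounds and diffusive lower bounds, see
\cite{HS}, \cite{LP}. We show that a nearly constant diagonal can take over the
role of the group invariance.

\bigskip
\noindent\textbf{General setup and basic facts}
\medskip

Let $(X,d)$ be a metric space with at least two points whose closed balls
$B(x,r)$ are compact. Let $m$ be a Radon measure with full support, and put
$V(x,r)=m(B(x,r))$. A \emph{heat kernel} is a function
$\p(t,x,y)=\p(t,y,x)\ge0$ with
\[
\int\p(t,x,z)\,dm(z)=1,\qquad \int\p(s,x,z)\,\p(t,z,y)\,dm(z)=\p(s+t,x,y).
\]
Its \emph{diagonal} is $q_t(x)=\p(t,x,x)$. We treat two cases together.

\begin{itemize}
\item[] \emph{Case 1.} Time runs through $(0,\infty)$, the kernel is continuous,
and we let $t\to0$. Times and radii in $(0,1]$ are called \emph{admissible}. We
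put $t_j=2^{-j}$.
\item[] \emph{Case 2.} $X$ is an infinite connected graph of bounded degree, $d$
is the graph distance and $m(x)=\deg x$. The numbers $\p(t,x,y)\,m(y)$ are the
$t$-step transition probabilities of simple random walk with holding probability
$1/2$, and we let $t\to\infty$. Positive integer times and radii $r\ge1$ are
\emph{admissible}. We put $t_j=2^j$.
\end{itemize}

The times $t_j$, $j\ge0$, are called \emph{dyadic}. Throughout the paper we assume
that there are $w,c,C>0$ such that, for all $x,y\in X$, $r>0$ and admissible $t$,
\begin{align}
V(x,2r)&\le C\,V(x,r),\label{VD}\\
\p(t,x,y)&\le \frac{C\,t}{V(x,R)\,R^w},\quad\text{where }R=\max\{t^{1/w},d(x,y)\},\label{UE}\\
\p(t,x,y)&\ge \frac{c}{V(x,t^{1/w})}\quad\text{if }d(x,y)\le c\,t^{1/w}.\label{NLE}
\end{align}
Condition \eqref{UE} is the upper bound for stable-like jump processes. In view of
\eqref{VD} it is weaker than the sub-Gaussian bound
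\[
\p(t,x,y)\le \frac{C}{V(x,t^{1/w})}\exp\Bigl(-c\bigl(d(x,y)^w/t\bigr)^{1/(w-1)}\Bigr).
\]
The space is \emph{$\alpha$-regular} if $V(x,r)\asymp r^\alpha$ for admissible $r$.
Then $q_t(x)\asymp t^{-d_s/2}$ with $d_s=2\alpha/w$.

The exponent $w$ can be increased artificially by taking a root of the metric.
The following definition is not affected by this. It asks that the triangle
inequality for $d^{w/2}$ fail badly in every ball.

\begin{definition}\label{def:an}\rm
The heat kernel is \emph{anomalous} if for every $\varepsilon>0$ there is
$\lambda\in(0,1)$ such that each ball $B(o,r)$, with $r$ and $\lambda r$
admissible, contains points $x_0,\dots,x_N$, $N\ge1$, with
\begin{equation}\label{A}
\sum_{i=1}^N\max\{d(x_{i-1},x_i),\lambda r\}^{w/2}\le\varepsilon\,d(x_0,x_N)^{w/2}.
\end{equation}
It is \emph{$\beta$-anomalous}, where $\beta>2$, if there are $c\in(0,1)$ and $C$
such that, for all admissible radii $\ell\le r$, each ball $B(o,r)$ contains
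points $x_0,\dots,x_N$ with
\begin{equation}\label{Ab}
d(x_0,x_N)\ge c\,r,\qquad d(x_{i-1},x_i)\le\ell,\qquad N\le C\,(r/\ell)^{w/\beta}.
\end{equation}
\end{definition}

Taking $\ell=\lambda r$ shows that the second property implies the first. The
main examples are the following.
\begin{enumerate}
\item The metric is geodesic, or bi-Lipschitz equivalent to a geodesic one, and
$w>2$. Subdividing a geodesic gives \eqref{Ab} with $\beta=w$.
\item $X$ is a graph as in Case 2 and $w>2$. Again $\beta=w$.
\item $X$ is a p.c.f.\ self-similar set with its resistance metric, and $d_s>1$.
This is proved in Theorem \ref{thm:pcf}.
\end{enumerate}

We measure the oscillation of the diagonal by the bounded sequence
\[
a_j(x)=\log\frac{q_{t_{j+1}}(x)}{q_{t_j}(x)}\,,\qquad j\ge0 .
\]
It converges when $q_t(x)$ varies regularly in $t$, and it is almost periodic in
the $p$-adic example of \cite{BCW}.

The paper is arranged as follows. In Section \ref{sec:angle} we show that a nearly
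constant diagonal makes the heat kernel Lipschitz with respect to $d^{w/2}$ over a
long range of scales. In Section \ref{sec:space} we deduce that the diagonal of an
anomalous kernel varies by a definite factor inside every ball.

Section \ref{sec:time} contains the main results. The set of points at which
$a_0,\dots,a_{N-1}$ stay close to any prescribed values has measure exponentially
small in $N$ (Theorem \ref{thm:exp}). Hence $(a_j(x))$ has positive entropy for
almost every $x$ (Theorem \ref{thm:main}). At such a point there is no asymptotic
formula
\[
\p(t,x,x)\sim \mathcal{R}(t)\,\mathcal{A}(\log t)
\]
with $\mathcal{R}$ regularly varying and $\mathcal{A}$ periodic or almost periodic.
For a $\beta$-anomalous kernel on an $\alpha$-regular space we also prove
(Theorem \ref{thm:amp}) that almost everywhere
\[
\frac{\limsup t^{d_s/2}\,\p(t,x,x)}{\liminf t^{d_s/2}\,\p(t,x,x)}
\ \ge\ 1+\frac12\bigl(20\cdot2^{d_s/2}\bigr)^{-2\beta/(\beta-2)} ,
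\]
whatever the constants in the assumptions are. In Case 2, ``almost everywhere''
refers to a unimodular random graph.

Finally, Section \ref{sec:fractals} deals with fractals and fractal graphs. We show
that on a self-similar space the results apply unless the scaling is classical in
a suitable metric, and we rule out that alternative for all p.c.f.\ sets with
$d_s>1$.

\section{The angle between two heat kernels}\label{sec:angle}

In this section the kernel need not be anomalous. We begin with two lemmas of a
standard kind. The constants $c,C$ may change from line to line.

\begin{lemma}\label{lem:basic}
For admissible $t$ the following hold.
\begin{enumerate}
\item[(i)] $q_t(x)\asymp1/V(x,t^{1/w})$ and $\p(t,x,y)\le C\,q_t(x)$. There is
$D_0\ge2$ such that $q_{t/2}\le D_0\,q_t$ whenever $t/2$ is admissible too.
\item[(ii)] $\int_{X\setminus B(x,r)}\p(t,x,z)\,dm(z)\le C\,t/r^w$ for all $r>0$.
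\item[(iii)] $\p(t,x,y)\le C\,t\,d(x,y)^{-w}\sqrt{q_t(x)q_t(y)}$ for $x\ne y$.
\end{enumerate}
Moreover, $t\mapsto\log q_t(x)$ is convex.
\end{lemma}

\begin{proof}
Part (i) is immediate from \eqref{VD}--\eqref{NLE}. For (ii), sum \eqref{UE} over
dyadic annuli. By \eqref{UE} and (i) we have $\p(t,x,y)\le Ct\,d(x,y)^{-w}q_t(x)$,
and symmetry gives (iii). In Case 1, convexity follows from continuity and the
Cauchy--Schwarz inequality $q_{s+t}^2\le q_{2s}\,q_{2t}$. In Case 2 the transition
operator is positive semidefinite, so that $q_t(x)$ is the $t$-th moment of a
measure on $[0,1]$.
\end{proof}

\begin{lemma}\label{lem:hoelder}
There is $\theta>0$ such that, for dyadic $t\ge d(x,y)^w$,
\[
\Bigl|\frac{\p(t,x,y)}{q_t(x)}-1\Bigr|+\Bigl|\frac{q_t(y)}{q_t(x)}-1\Bigr|
\le C\Bigl(\frac{d(x,y)^w}{t}\Bigr)^{\theta}.
\]
\end{lemma}

\begin{proof}
Let $0\le f\le1$ and $u_t(x)=\int\p(t,x,z)f(z)\,dm(z)$. Put
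$\tau(x,y)=d(x,y)^w+\varepsilon$, where $\varepsilon>0$ is arbitrary in Case 1 and
$\varepsilon=1$ in Case 2. For $\theta\in(0,1/2)$ and an admissible $T$, let $H$ be
the supremum of
\begin{equation}\label{quot}
t^\theta\,|u_t(x)-u_t(y)|\big/\tau(x,y)^\theta
\end{equation}
over all $x,y$ and admissible $t\le T$. It is finite.

Given $x,y,t$, let $s=A\,\tau(x,y)$, rounded up to an integer in Case 2, where $A$
is a large constant. If $s>t/2$, then \eqref{quot} is at most $(4A)^\theta$.
Suppose that $s\le t/2$. By \eqref{NLE} and \eqref{VD}, for $A$ large both
$\p(s,x,\cdot)$ and $\p(s,y,\cdot)$ are at least $c/V(x,s^{1/w})$ on
$B(x,c\,s^{1/w})$. So there are random points $Y,Y'$ with these densities and
$\mathbb{P}(Y\ne Y')\le1-c_0$, where $c_0>0$ is a constant. Lemma
\ref{lem:basic}(ii) gives $\mathbb{E}\,\tau(Y,Y')^{1/2}\le C_1\tau(x,y)^{1/2}$.
By H\"older's inequality,
\begin{align*}
|u_t(x)-u_t(y)|&\le\mathbb{E}\,|u_{t-s}(Y)-u_{t-s}(Y')|\\
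&\le H\,(t/2)^{-\theta}\,C_1^{2\theta}(1-c_0)^{1-2\theta}\,\tau(x,y)^\theta .
\end{align*}
Fix $\theta$ so small that $\vartheta=2^\theta C_1^{2\theta}(1-c_0)^{1-2\theta}<1$.
Then $H\le\max\{(4A)^\theta,\vartheta H\}$, whence $H\le(4A)^\theta$.

In Case 1 let $\varepsilon\to0$. In Case 2 note that $\tau\le2d^w$ off the
diagonal. In both cases $|u_t(x)-u_t(y)|\le C(d(x,y)^w/t)^\theta$. Applying this at
time $t/2$ to a multiple of $\p(t/2,\cdot,z)$, we get
\[
|\p(t,x,z)-\p(t,y,z)|\le C\,q_t(z)\,\bigl(d(x,y)^w/t\bigr)^\theta .
\]
Now take $z=x$ and $z=y$, and use that $q_t(y)\le Cq_t(x)$ by \eqref{VD}. The time
$t=1$ of Case 2 is covered by Lemma \ref{lem:basic}(i).
\end{proof}

For dyadic $t$, with $t\ge2$ in Case 2, the function
$\p(t/2,x,\cdot)/\sqrt{q_t(x)}$ is a unit vector in $\mathcal{L}^2(X,m)$. Let
$\Theta_t(x,y)$ be the distance between the vectors belonging to $x$ and $y$. Then
$\Theta_t$ satisfies the triangle inequality, and
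\begin{equation}\label{Theta}
\Theta_t(x,y)^2=2-\frac{2\,\p(t,x,y)}{\sqrt{q_t(x)q_t(y)}}\,.
\end{equation}
By Lemmas \ref{lem:hoelder} and \ref{lem:basic}(iii) there is $C_0\ge2$ such that
\begin{equation}\label{C0}
\Theta_t(x,y)\le1\ \text{ if }\ t\ge C_0\,d(x,y)^w,\qquad
\Theta_t(x,y)>1\ \text{ if }\ t\le d(x,y)^w/C_0 .
\end{equation}

\begin{definition}\label{def:flat}\rm
Let $\delta>0$ and $D,L\ge2$. Let $r\le1$ in Case 1 and $r^w\ge2L$ in Case 2. The
ball $B(o,r)$ is \emph{$(\delta,D,L)$-flat} if
\[
q_t(y)\le(1+\delta)\,q_t(x)\quad\text{and}\quad q_{t/2}(x)\le D\,q_t(x)
\]
for all $x,y\in B(o,r)$ and all dyadic $t\in[r^w/L,\,r^w]$.
\end{definition}

The next proposition is the key estimate. The exponent $1/2$ in it is the one of
classical diffusion, and the factor in front involves only $D$.

\begin{proposition}\label{pro:key}
Let $D\ge2$ and $0<\delta\le1/(100D)$. There is $\zeta\in(0,1)$, independent of
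$L$, with the following property. Suppose that $B(o,r)$ is $(\delta,D,L)$-flat,
that $x,y\in B(o,r/2)$, and that $s,t$ are dyadic times with
\[
2r^w/L\le s\le t\le\zeta\,r^w\quad\text{and}\quad s/t\ge\delta .
\]
If $\Theta_s(x,y)\le1$, then $\Theta_t(x,y)\le5D\sqrt{s/t}$.
\end{proposition}

\begin{proof}
Write $B=B(o,r)$ and $k_x=\p(s/2,x,\cdot)$. By Lemma \ref{lem:basic}(i) and (ii) we
can choose $\zeta$ so small that
\begin{equation}\label{tail}
\int_{X\setminus B}k_x(z)\,\p(u,v,z)\,dm(z)\le\frac\delta2\,q_u(v)
\end{equation}
for all $x\in B(o,r/2)$, $v\in X$ and admissible $u$.

\smallskip\noindent\textbf{Step 1. The mean displacement.}
By convexity of $\log q_t(x)$ and flatness,
\[
\int k_x(z)\,\p(t,x,z)\,dm(z)=q_{t+s/2}(x)
\ge q_t(x)\Bigl(\frac{q_t(x)}{q_{t/2}(x)}\Bigr)^{s/t}
\ge\Bigl(1-\frac st\log D\Bigr)q_t(x).
\]
We remove the part of the integral outside $B$ by \eqref{tail}, and use
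$q_t(z)\le(1+\delta)q_t(x)$ inside $B$. As $(1+\delta)^{-1/2}\ge1-\delta/2$, this
gives
\[
\int k_x(z)\,\frac{\p(t,x,z)}{\sqrt{q_t(x)q_t(z)}}\,dm(z)
\ge1-\delta-\frac st\log D\ge1-\frac{Ds}{t}\,.
\]
In the last step we used $\delta\le s/t$ and $1+\log D\le D$. By \eqref{Theta},
\begin{equation}\label{mean}
\int\Theta_t(x,z)^2\,k_x(z)\,dm(z)\le2Ds/t .
\end{equation}
The same holds for $y$.

\smallskip\noindent\textbf{Step 2. The overlap.}
Put $g=\sqrt{q_s(x)q_s(y)}$. The assumption $\Theta_s(x,y)\le1$ says that
$\int k_xk_y\,dm=\p(s,x,y)\ge g/2$. By \eqref{tail}, the part of this integral
outside $B$ is at most
\[
\frac\delta2\,q_{s/2}(y)\le\frac\delta2\,D\sqrt{1+\delta}\;g\le\frac g{100}\,.
\]
For $z\in B$, the Cauchy--Schwarz inequality and flatness give
\[
k_x(z)\le\sqrt{q_{s/2}(x)q_{s/2}(z)}\le\sqrt{(1+\delta)\,q_{s/2}(x)q_{s/2}(y)}
\le\sqrt{1+\delta}\,D\,g,
\]
and likewise for $k_y(z)$. Since $k_xk_y=\min\{k_x,k_y\}\max\{k_x,k_y\}$, we obtain
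\begin{equation}\label{overlap}
\int\min\{k_x,k_y\}\,dm\ge\frac{0.49}{\sqrt{1+\delta}\,D}\ge\frac1{3D}\,.
\end{equation}

Now integrate $\Theta_t(x,y)^2\le2\,\Theta_t(x,z)^2+2\,\Theta_t(y,z)^2$ against
$\min\{k_x,k_y\}\,dm$. By \eqref{mean} and \eqref{overlap} we get
$\Theta_t(x,y)^2\le24D^2s/t$.
\end{proof}

\section{Oscillation in space}\label{sec:space}

We now apply Proposition \ref{pro:key} along the chains of Definition
\ref{def:an}. Radii are restricted as in Definition \ref{def:flat}.

\begin{theorem}\label{thm:space}
\begin{enumerate}
\item[(a)] If the heat kernel is anomalous, then there are $\delta>0$ and $L$ such
that every ball $B(o,r)$ contains points $x,y$ with
\[
q_t(y)>(1+\delta)\,q_t(x)\quad\text{for some dyadic }t\in[r^w/L,\,r^w].
\]
\item[(b)] Let the heat kernel be $\beta$-anomalous, let $D\ge2$, and put
\[
\delta=\tfrac12\,(10D)^{-2\beta/(\beta-2)}.
\]
Then there is $L$ such that no ball is $(\delta,D,L)$-flat.
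\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $\lambda$ correspond to $\varepsilon=1/(10D_0C_0)$ in Definition
\ref{def:an}. Put
\[
\delta=\min\{(\lambda/2)^w,\,1/(100D_0)\},
\]
take $\zeta$ from Proposition \ref{pro:key} with $D=D_0$, and put
$L=2(2/\lambda)^w/\zeta$. If the assertion fails for $B(o,r)$, then this ball is
$(\delta,D_0,L)$-flat.

Let $\rho=\zeta^{1/w}r/2$. Then $(\lambda\rho)^w=2r^w/L$, so $\rho$ and
$\lambda\rho$ are admissible. Choose $x_0,\dots,x_N\in B(o,\rho)$ as in \eqref{A}.
Write $\ell=d(x_0,x_N)\le2\rho$ and $\ell_i=\max\{d(x_{i-1},x_i),\lambda\rho\}$.
Choose powers of two $t$ and $s_i$ with
\[
\ell^w/(2C_0)<t\le\ell^w/C_0\,,\qquad C_0\,\ell_i^w\le s_i<2C_0\,\ell_i^w .
\]
By \eqref{A},
\[
\sum_{i=1}^N\sqrt{s_i/t}\le2C_0\,\varepsilon=\frac1{5D_0}\,.
\]
In particular $s_i\le t$. Also $t\le\zeta r^w$, $s_i\ge2r^w/L$ and
$s_i/t\ge(\lambda/2)^w\ge\delta$. By \eqref{C0} we have
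$\Theta_{s_i}(x_{i-1},x_i)\le1$. Proposition \ref{pro:key} and the triangle
inequality yield $\Theta_t(x_0,x_N)\le1$, which contradicts \eqref{C0}.

\smallskip
(b) Here we iterate, so that the constants of the assumptions drop out. Let $M$ be
the least power of two exceeding $(10D)^{2\beta/(\beta-2)}$. Then $\delta\le1/M$,
$\delta\le1/(100D)$, and
\[
K:=\Bigl\lfloor\frac{\sqrt M}{5D}\Bigr\rfloor\ge\frac{\sqrt M}{10D}>M^{1/\beta}.
\]
Take $\zeta$ from Proposition \ref{pro:key} and $c$ from \eqref{Ab}. Given $r$, let
$T$ be the largest power of two not exceeding $\min\{\zeta r^w,(cr/2)^w/C_0\}$. Put
$s=M^{-n}T$ and $\ell=(s/C_0)^{1/w}$. For the radii $\ell$ and $r/2$, the bound on
$N$ in \eqref{Ab} is at most $C'M^{n/\beta}$, with $C'$ independent of $n$ and $r$.
Fix $n$ with $C'M^{n/\beta}\le K^n$. Then fix $L$, independent of $r$, with
$s/C_0\ge r^w/L$.

Suppose that $B(o,r)$ is $(\delta,D,L)$-flat. The radius $\ell$ is admissible, so
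$B(o,r/2)$ contains a chain $x_0,\dots,x_N$ as in \eqref{Ab}. Repeating its last
point, we may assume $N=K^n$. We claim that for $j=0,\dots,n$,
\[
\Theta_{M^js}\bigl(x_{(i-1)K^j},\,x_{iK^j}\bigr)\le1,\qquad i=1,\dots,K^{n-j}.
\]
For $j=0$ this is \eqref{C0}. If it holds for some $j<n$, then by Proposition
\ref{pro:key} each of these pairs is at distance at most $5D/\sqrt M\le1/K$ with
respect to $\Theta_{M^{j+1}s}$. Adding up $K$ consecutive pairs gives the claim for
$j+1$. For $j=n$ we get $\Theta_T(x_0,x_N)\le1$. Since $d(x_0,x_N)\ge cr/2$, this
contradicts \eqref{C0}.
\end{proof}

\section{Oscillation in time}\label{sec:time}

We first say what a typical point is. In Case 1 we put $\mu=m$ and fix an
arbitrary ball $B_0$. In Case 2 all vertices of one graph have the same
asymptotics, by Lemma \ref{lem:hoelder}, so the graph itself has to be random. We
let $(X,\mathfrak{o})$ be a \emph{unimodular} random rooted graph \cite{AL}. This
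means that the mass transport principle
\[
\mathbb{E}\sum_{y}F(X,\mathfrak{o},y)=\mathbb{E}\sum_{x}F(X,x,\mathfrak{o})
\]
holds for every measurable $F\ge0$ which is invariant under isomorphisms. We
require that our assumptions, including the bound on the degrees, hold almost
surely with non-random constants. We put $B_0=X$ and
$\mu(E)=\mathbb{P}(\mathfrak{o}\in E)$. All sets $E$ below are defined in terms of
the graph, without reference to the root. By mass transport, $\mu(E)=0$ then means
that $E$ is almost surely empty.

Write $r_n=t_n^{1/w}$ and $E^r=\{x:d(x,E)\le r\}$. For $c_1\in(0,1)$, a set $E$ is
\emph{$c_1$-porous at scale $r$} if every ball of radius $r$ contains a point $y$
with $B(y,c_1r)\cap E=\emptyset$. We need the familiar fact that porous sets are
small, in a form which covers both cases.

\begin{lemma}\label{lem:porous}
Let $E\subset B_0$ be $c_1$-porous at the scales $r_n$, $n\in I$, where $I$ is
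finite and non-empty. Let $r_*$ be the smallest of these scales. Then
\[
\mu\bigl(E^{c_1r_*/4}\bigr)\le C\,e^{-c_2|I|}.
\]
Here $c_2>0$ depends on $c_1$, and $C$ depends on $B_0$. Neither depends on $E$ or $I$.
\end{lemma}

\begin{proof}
Let $r$ be one of the scales, $U=E^{c_1r/4}$ and $W=E^{3r}\setminus U$. For
$x\in U$ choose $y\in B(x,r)$ with $B(y,c_1r)\cap E=\emptyset$. Then
$B(y,c_1r/2)\subset W\cap B(x,2r)$, so $m(W\cap B(x,2r))\ge c\,V(x,2r)$ by
\eqref{VD}. Therefore
\[
c\,\mu(U)\le\int_U\frac{m(W\cap B(x,2r))}{V(x,2r)}\,d\mu(x)\le C\,\mu(W).
\]
The second inequality uses $V(x,2r)\asymp V(z,2r)$ for $d(x,z)\le2r$, together
with Fubini's theorem in Case 1, and with mass transport and the bound on the
degrees in Case 2. It follows that
\begin{equation}\label{decay}
\mu(E^{c_1r/4})\le(1-c')\,\mu(E^{3r})
\end{equation}
for some $c'>0$. Choose $k$ with $3\cdot2^{-k/w}\le c_1/4$. Some residue class
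modulo $k$ contains at least $|I|/k$ elements of $I$. Apply \eqref{decay}
successively at the corresponding scales, in increasing order. The last
neighbourhood has measure at most $m(B_0^3)$ in Case 1, and at most $1$ in Case 2.
\end{proof}

\begin{theorem}\label{thm:exp}
Let the heat kernel be anomalous. There are $\eta,h>0$, independent of $B_0$, and a
constant $C$, such that for all $N\ge1$ and all real $b_0,\dots,b_{N-1}$,
\[
\mu\Bigl\{x\in B_0:\ \frac1N\sum_{j=0}^{N-1}|a_j(x)-b_j|\le\eta\Bigr\}\le C\,e^{-2hN}.
\]
In Case 1 the same bound holds for the $c\,r_N$-neighbourhood of this set, for some
constant $c>0$.
\end{theorem}

\begin{proof}
\textbf{Step 1. A hole in every ball.}
Take $\delta$ and $L$ from Theorem \ref{thm:space}(a). By Lemma \ref{lem:hoelder}
there is an integer $J$ with $2^J\ge L$ such that
\[
\bigl|\log\bigl(q_T(y)/q_T(x)\bigr)\bigr|\le\tfrac12\log(1+\delta)
\quad\text{if }\ n>J,\ \ d(x,y)\le2r_n,\ \ T=2^Jt_n .
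\]
Let $J<n\le N-J$ and $o\in X$. Theorem \ref{thm:space}(a) gives $x,y\in B(o,r_n)$
and a dyadic $t\in[2^{-J}t_n,t_n]$ with $\log(q_t(y)/q_t(x))>\log(1+\delta)$. Up to
sign, the difference of the logarithms at times $t$ and $T$ is a sum of terms
$a_j(y)-a_j(x)$ with distinct $j\in[n-J,n+J)$. So for one such $j$,
\[
|a_j(y)-a_j(x)|\ge4\eta_1,\qquad\text{where}\quad\eta_1=\frac{\log(1+\delta)}{16J}\,.
\]
At one of the two points, say at $y$, we have $|a_j(y)-b_j|\ge2\eta_1$. Both $t_j$
and $t_{j+1}$ are at least $2^{-J}t_n$. Hence Lemma \ref{lem:hoelder} provides a
constant $c_1\in(0,1)$ such that
\begin{equation}\label{hole}
|a_j(z)-b_j|>\eta_1\quad\text{for all }z\in B(y,c_1r_n).
\end{equation}

\noindent\textbf{Step 2. Counting scales.}
Let $0<\kappa\le1/(8J)$ and $\eta=\kappa\eta_1$. The set in the theorem is covered
by the sets
\[
E_S=\{x\in B_0:\ |a_j(x)-b_j|\le\eta_1\text{ for all }j<N,\ j\notin S\},
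\]
where $S\subset\{0,\dots,N-1\}$ and $|S|\le\kappa N$. By \eqref{hole}, $E_S$ is
$c_1$-porous at scale $r_n$ whenever $J<n\le N-J$ and $[n-J,n+J)$ does not meet
$S$. For $N\ge8J$ there are at least $N-2J-2J\kappa N\ge N/2$ such $n$. By Lemma
\ref{lem:porous},
\[
\mu(E_S)\le C\,e^{-c_2N/2},
\]
and in Case 1 the same holds for the $c_1r_N/4$-neighbourhood of $E_S$. The
constant $c_2$ does not depend on $\kappa$. The number of sets $S$ is at most
$(e/\kappa)^{\kappa N}$, which is at most $e^{c_2N/4}$ if $\kappa$ is small. This
proves the theorem with $h=c_2/8$. The values $N<8J$ are absorbed by $C$.
\end{proof}

For a bounded sequence $a=(a_j)_{j\ge0}$, let $\mathcal{N}(a,n,\varepsilon)$ be the
least number of balls of radius $\varepsilon$ in $(\mathbb{R}^n,\|\cdot\|_\infty)$
needed to cover all the blocks $(a_k,\dots,a_{k+n-1})$, $k\ge0$. The
\emph{entropy} of $a$ is
\[
\sup_{\varepsilon>0}\ \limsup_{n\to\infty}\frac1n\log\mathcal{N}(a,n,\varepsilon).
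\]
This is the topological entropy of the shift on the orbit closure of $a$.

\begin{theorem}\label{thm:main}
Let the heat kernel be anomalous, and let $\eta,h$ be as in Theorem \ref{thm:exp}.
\begin{enumerate}
\item[(i)] For $\mu$-almost every $x$, the sequence $(a_j(x))$ has entropy at least
$h$. At such a point there are no regularly varying function $\mathcal{R}$ and no
continuous almost periodic function $\mathcal{A}$ with $\inf\mathcal{A}>0$ for which
\[
\p(t,x,x)\sim\mathcal{R}(t)\,\mathcal{A}(\log t).
\]
In particular, $\p(t,x,x)$ does not vary regularly.
\item[(ii)] Let $f$ be any positive function of time. For $\mu$-almost every $x$,
the quotient $g(t)=\p(t,x,x)/f(t)$ satisfies
\[
\liminf_{N\to\infty}\frac1N\sum_{j=0}^{N-1}\Bigl|\log\frac{g(t_{j+1})}{g(t_j)}\Bigr|\ge\eta .
\]
In particular, it has no positive finite limit.
\item[(iii)] In Case 1, if $X$ is $\alpha$-regular, then the exceptional sets in (i)
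and (ii) have Hausdorff dimension at most $\alpha-hw/\log2$.
\end{enumerate}
\end{theorem}

\begin{proof}
It suffices to consider points of $B_0$.

(i) Suppose that $(a_j(x))$ has entropy less than $h$. Then for some $n$ its blocks
of length $n$ are covered by at most $e^{hn}$ balls of radius $\eta/2$. So there is
a set $W\subset\mathbb{Q}^n$ with $|W|\le e^{hn}$ such that each block is within
$\eta$ of $W$. Let $Z_W$ be the set of all points of $B_0$ with this last property.
For $x\in Z_W$ and $N=kn$, the vector $(a_0(x),\dots,a_{N-1}(x))$ is within $\eta$
of one of the at most $e^{hN}$ concatenations of $k$ elements of $W$. Theorem
\ref{thm:exp} gives $\mu(Z_W)\le Ce^{-hN}$ for every $k$. Thus $\mu(Z_W)=0$, and
there are only countably many pairs $(n,W)$.

If $\p(t,x,x)\sim\mathcal{R}(t)\mathcal{A}(\log t)$, then $(a_j(x))$ is the sum of
a convergent sequence and an almost periodic one. Its shifts then form a totally
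bounded subset of $\ell^\infty$. So $\mathcal{N}(a,n,\varepsilon)$ is bounded in
$n$, and the entropy is $0$.

(ii) Let $E_N$ be the set of Theorem \ref{thm:exp} for
$b_j=\log(f(t_{j+1})/f(t_j))$. An exceptional point lies in infinitely many $E_N$,
and the Borel--Cantelli lemma applies.

(iii) If the $c\,r_N$-neighbourhood of a set has measure at most $Ce^{-hN}$, then by
$\alpha$-regularity the set is covered by
\[
C\,e^{-hN}r_N^{-\alpha}=C\,r_N^{-\alpha+hw/\log2}
\]
balls of radius $r_N$. This applies to $Z_W$ for all multiples $N$ of $n$, and to
each $E_N$. Since $r_N$ decreases geometrically, the bound follows for $Z_W$ and
for $\limsup E_N$.
\end{proof}

The numbers $\eta$ and $h$ depend on all the constants in the assumptions. For the
amplitude there is a bound which depends on the exponents only.

\begin{theorem}\label{thm:amp}
Let $X$ be $\alpha$-regular, let the heat kernel be $\beta$-anomalous, and put
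$\gamma=\alpha/w=d_s/2$. Then for $\mu$-almost every $x$,
\[
\limsup t^\gamma\,\p(t,x,x)\ge
\Bigl(1+\tfrac12\,(20\cdot2^\gamma)^{-2\beta/(\beta-2)}\Bigr)\liminf t^\gamma\,\p(t,x,x).
\]
\end{theorem}

\begin{proof}
Take $\delta$ and $L$ from Theorem \ref{thm:space}(b) with $D=2^{\gamma+1}$, so that
the factor in the statement is $1+\delta$. The upper and lower limits are positive
and finite. So the exceptional points of $B_0$ are covered by the countably many
sets
\[
E=\{x\in B_0:\ u\le t_j^\gamma\,q_{t_j}(x)\le v\ \text{ for all }j\ge j_0\},
\]
where $j_0\in\mathbb{N}$ and $u,v$ are rational with $0<u<v<(1+\delta)u$.

Fix such a set, and choose $u'<u$ and $v'>v$ with $v'\le(1+\delta)u'$. By Lemma
\ref{lem:hoelder} there is $c_1\in(0,1)$ such that, for all large $n$,
\[
u'\le t^\gamma q_t(y)\le v'\quad\text{for }y\in E^{c_1r_n}\text{ and dyadic }t\in[t_n/(2L),\,t_n].
\]
Since $2^\gamma(1+\delta)\le D$, a ball of radius $r_n$ contained in $E^{c_1r_n}$
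would be $(\delta,D,L)$-flat. There is no such ball. Hence $E$ is $c_1$-porous at
scale $r_n$ for all large $n$, and $\mu(E)=0$ by Lemma \ref{lem:porous}.
\end{proof}

\begin{remark}\rm
Anomaly cannot be dropped, as Brownian motion on $\mathbb{R}^n$ shows. Nor can it
be replaced by the bare inequality $w>2$. The fractional derivative of order $w$ on
$\mathbb{Q}_p$ satisfies \eqref{VD}--\eqref{NLE} for every $w>0$, see \cite{BGPW},
and by \cite{BCW} its oscillation is periodic. In that example $d^{w/2}$ is again
an ultrametric. The exceptional set in Theorem \ref{thm:main}(i) need not be empty:
at a corner of the Sierpi\'nski gasket, self-similarity makes $t^{d_s/2}\p(t,x,x)$
asymptotically periodic in $\log t$.\hfill\rule{0.5em}{0.5em}
\end{remark}

\section{Fractals and fractal graphs}\label{sec:fractals}

We start with situations in which the hypotheses are available in the literature.

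\begin{example}\rm
On every generalised Sierpi\'nski carpet, the Euclidean metric is bi-Lipschitz
equivalent to a geodesic one, and Brownian motion satisfies sub-Gaussian bounds
\cite{BB} with $w>2$, see \cite{Ka3}. The same is true on the Sierpi\'nski gasket
\cite{BP}. Thus Theorems \ref{thm:main} and \ref{thm:amp} hold, with $\beta=w$.

The bounds are stable when the Dirichlet form is replaced by a comparable one
\cite{BBK}. So the theorems hold for all symmetric uniformly elliptic operators
with measurable coefficients on these spaces. No choice of the coefficients can
push the amplitude below the bound of Theorem \ref{thm:amp}. The theorems also
apply to the stable-like jump processes on these spaces whose index lies strictly
between $2$ and the walk dimension, by the estimates of
\cite{CKW}.\hfill\rule{0.5em}{0.5em}
\end{example}

\begin{example}\rm
Choose a uniform root in the finite Sierpi\'nski graph of level $n$, and let
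$n\to\infty$. Any local weak limit is unimodular \cite{AL}. Each of its balls also
occurs in the standard infinite Sierpi\'nski graph, so it inherits the sub-Gaussian
bounds of \cite{Jo}, with $w=\log5/\log2$. Hence almost surely the return
probabilities oscillate with positive entropy at every vertex. Periodic behaviour
as in \cite{GW} is therefore exceptional among Sierpi\'nski
graphs.\hfill\rule{0.5em}{0.5em}
\end{example}

Next we drop the assumption that the metric is geodesic. For self-similar spaces
there is a simple alternative.

\begin{proposition}\label{pro:dich}
In Case 1, suppose that for every $o\in X$ and $r\le1$ there is a map
$\varphi:X\to B(o,r)$ with $d(\varphi x,\varphi y)\asymp r\,d(x,y)$, uniformly in
$o$ and $r$. Then one of the following holds.
\begin{enumerate}
\item[(a)] There is a metric $d_*\asymp d^{w/2}$. With respect to $d_*$, the bounds
\eqref{VD}--\eqref{NLE} hold with the classical exponent $2$.
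\item[(b)] The heat kernel is anomalous, so that Theorem \ref{thm:main} applies.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d_*(x,y)$ be the infimum of $\sum_i d(x_{i-1},x_i)^{w/2}$ over all finite
chains from $x$ to $y$. It satisfies the triangle inequality, and
$d_*\le d^{w/2}$. If $d_*\ge c\,d^{w/2}$ for some $c>0$, we have (a). Otherwise
there are chains of distinct points for which the sum is an arbitrarily small
multiple of $d(x_0,x_N)^{w/2}$. The images of one such chain under the maps
$\varphi$ have the same property, up to a fixed factor. Their steps are at least
$\lambda r$, with $\lambda>0$ independent of $o$ and $r$. This is \eqref{A}.
\end{proof}

Finally, let $X$ be a connected p.c.f.\ self-similar set with maps $F_i$, finite
boundary $V_0$, and a regular harmonic structure with weights $\varrho_i\in(0,1)$.
We recall what we need from \cite[Chapters 3 and 4]{Ki}. For a word
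$\ii=i_1\dots i_n$ put $F_\ii=F_{i_1}\circ\dots\circ F_{i_n}$ and
$\varrho_\ii=\varrho_{i_1}\cdots\varrho_{i_n}$. A \emph{partition} is a finite set
$\Lambda$ of words such that each infinite word has exactly one prefix in
$\Lambda$. The resistance form $\E$ satisfies
\begin{equation}\label{ss}
\E(g,u)=\sum_{\ii\in\Lambda}\varrho_\ii^{-1}\,\E(g\circ F_\ii,\,u\circ F_\ii)
\end{equation}
for every partition. We write $\E(g)=\E(g,g)$.

The harmonic functions form a space of dimension $|V_0|$, which is preserved by
$g\mapsto g\circ F_i$. For harmonic $g$ and any $u$ of finite energy,
\[
\E(g,u)=\sum_{v\in V_0}\partial g(v)\,u(v).
\]
The map $g\mapsto\partial g$ is a bijection from harmonic functions modulo
constants onto the functions on $V_0$ with sum $0$. Every function on
$V_\Lambda=\bigcup_{\ii\in\Lambda}F_\ii(V_0)\supset V_0$ has a \emph{piecewise
harmonic} extension $u$, that is, one for which all $u\circ F_\ii$,
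$\ii\in\Lambda$, are harmonic. Let $\Lambda_r$ be the partition obtained by stopping
each word as soon as $\varrho_\ii\le r$. Each point lies in a uniformly bounded
number of the cells $F_\ii(X)$, $\ii\in\Lambda_r$.

Let $d(x,y)=\sup_u|u(x)-u(y)|^2/\E(u)$ be the resistance metric. It satisfies
$d(F_\ii x,F_\ii y)\le\varrho_\ii\,d(x,y)$. Define $\alpha$ by
$\sum_i\varrho_i^\alpha=1$, and let $m$ be the self-similar measure with weights
$\varrho_i^\alpha$. Then $X$ is $\alpha$-regular, and the Neumann heat kernel
satisfies \eqref{VD}--\eqref{NLE} with $w=\alpha+1$, see \cite{HK}, \cite{Ku}. Thus
$d_s=2\alpha/(\alpha+1)$.

\begin{theorem}\label{thm:pcf}
If $d_s>1$, then this heat kernel is $\beta$-anomalous for some $\beta>2$.
Consequently Theorems \ref{thm:main} and \ref{thm:amp} hold for it.
\end{theorem}

The unit interval shows that $d_s=1$ has to be excluded. Chains as in \eqref{Ab}
with $\beta=2$ are known to exist, see \cite{HK}, \cite{Mu}. We gain a power by
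comparing energy with volume at each scale, an idea which is used in proofs of the
singularity of energy measures, cf.\ \cite{Hi}.

\medskip
\begin{proof}
The assumption means that $\alpha>1$. For harmonic $g$ put
$e_g(\ii)=\varrho_\ii^{-1}\E(g\circ F_\ii)$. Let $u$ be piecewise harmonic for a
partition $\Lambda$, and suppose that it oscillates by at most $1$ on each
$F_\ii(V_0)$. By \eqref{ss} and the Cauchy--Schwarz inequality,
\begin{equation}\label{flux}
|\E(g,u)|\le C\sum_{\ii}\sqrt{e_g(\ii)/\varrho_\ii}\,,
\end{equation}
where the sum is over those $\ii\in\Lambda$ for which $u\circ F_\ii$ is not constant.

\smallskip\noindent\textbf{Step 1. Energy is not proportional to volume.}
Suppose that $g$ is harmonic and $e_g(\ii)=\varrho_\ii^\alpha$ for all words. Choose
$v\in V_0$ with $\partial g(v)\ne0$. Let $u$ be piecewise harmonic for $\Lambda_r$,
equal to $1$ at $v$ and to $0$ on the rest of $V_{\Lambda_r}$. The sum in
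\eqref{flux} has boundedly many terms, so
$|\partial g(v)|\le C\,r^{(\alpha-1)/2}$. Letting $r\to0$ gives a contradiction.

\smallskip\noindent\textbf{Step 2. A uniform gain.}
For harmonic $g$ with $\E(g)=1$ put
\[
S_k(g)=\sum_{|\ii|=k}\sqrt{e_g(\ii)\,\varrho_\ii^\alpha}\,.
\]
Both $e_g(\ii)$ and $\varrho_\ii^\alpha$ are additive under refinement, with total
mass $1$. By the Cauchy--Schwarz inequality, $S_k(g)\le1$ and $S_k(g)$ is
non-increasing in $k$. By Step 1, $S_k(g)<1$ for some $k$. The open sets
$\{S_k<1\}$ therefore increase and cover the compact unit sphere of harmonic
functions modulo constants. So there are $k$ and $\vartheta<1$ with
$S_k\le\vartheta$ on the whole sphere.

Choose $\varepsilon\in(0,1/2)$ with $\vartheta\,(\min_i\varrho_i)^{-k\varepsilon}\le1$.
For any harmonic $g$ put $G(\ii)=\sqrt{e_g(\ii)}\,\varrho_\ii^{\alpha/2-\varepsilon}$.
Applying the bound on $S_k$ to the normalised function $g\circ F_\ii$, when it is
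not constant, we obtain
\begin{equation}\label{super}
\sum_{|\jj|=k}G(\ii\jj)\le G(\ii)\quad\text{for every word }\ii .
\end{equation}

\noindent\textbf{Step 3. Short chains.}
Fix distinct $v,v'\in V_0$ and a harmonic $g$ with $\E(g,u)=u(v')-u(v)$ for all $u$.
For $\sigma\in(0,1]$ let $\Lambda$ be the partition obtained by reading $k$ letters
at a time and stopping as soon as $\varrho_\ii\le\sigma$. Then
$\varrho_\ii\asymp\sigma$ on $\Lambda$, and
$\sum_{\ii\in\Lambda}G(\ii)\le\sqrt{\E(g)}$ by \eqref{super}.

Join two points of $V_\Lambda$ if they lie in the same set $F_\ii(V_0)$,
$\ii\in\Lambda$. The resulting graph is connected, because $X$ is. Let $u$ be the
piecewise harmonic extension of the graph distance from $v$. By \eqref{flux},
\[
u(v')=\E(g,u)\le C\sum_{\ii\in\Lambda}G(\ii)\,\varrho_\ii^{-(\alpha+1)/2+\varepsilon}
\le C\,\sigma^{-w/\beta},\qquad \beta=\frac{w}{w/2-\varepsilon}>2 .
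\]
So $v$ and $v'$ are joined by a chain with at most $C\sigma^{-w/\beta}$ steps, each
of length at most $\sigma\operatorname{diam}X$.

Now let $o\in X$ and $\ell\le r\le1$. Put $r'=r/(1+\operatorname{diam}X)$ and choose
$\ii\in\Lambda_{r'}$ with $o\in F_\ii(X)$. Then $F_\ii(X)\subset B(o,r)$. The image
under $F_\ii$ of the chain with $\sigma=\ell/r$ has steps of length at most $\ell$.
The piecewise harmonic function which is $1$ at $F_\ii v$ and $0$ on the rest of
$V_{\Lambda_{r'}}$ has energy at most $C/r$. Hence
$d(F_\ii v,F_\ii v')\ge c\,r$, and \eqref{Ab} is proved.
\end{proof}

\begin{remark}\rm
Two questions are not decided by our results. The first concerns diffusions with
classical scaling and non-integer dimension, such as those on the spaces of
\cite{La}. We do not know whether, for a diffusion satisfying
\eqref{VD}--\eqref{NLE}, regular variation of the diagonal on a set of positive
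measure forces $d_s$ to be an integer. The second concerns the heat trace
$\int\p(t,x,x)\,dm(x)$ of the Sierpi\'nski carpet. Pointwise oscillation does not
imply oscillation of the trace: on non-lattice p.c.f.\ sets with $d_s>1$, Theorem
\ref{thm:pcf} applies, while the normalised trace converges by
\cite{KL}.\hfill\rule{0.5em}{0.5em}
\end{remark}

\end{document}
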